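\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}

\title{Sylow and Hall alternatives for pseudofinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ould Houcine and Point proved a Tits alternative for pseudofinite groups under a bound on Pr\"ufer ranks. We prove an alternative which needs no such bound and which locates the free subgroup. If $G$ is an ultraproduct of finite groups and $H$ is an ultraproduct of Hall $\pi$-subgroups of them, then either $H$ contains a nonabelian free group, or $G$ has a finite normal series whose factors are ultraproducts of nilpotent $\pi$-groups, of $\pi'$-groups, or of direct products of simple groups. When only finitely many primes are involved, it follows that $G$ is amenable if and only if its Sylow subgroups are. The underlying theorem on finite groups solves Wilson's problem on the $p$-length (Kourovka Notebook, 9.68).
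\end{abstract}
\maketitle

\section{Introduction}

A group is called \emph{pseudofinite} if it satisfies all first-order sentences which hold in every finite group. The basic examples are the ultraproducts of finite groups, and every pseudofinite group is an elementary subgroup of one of these.

By a theorem of J.~Tits \cite{Ti}, a linear group which does not contain the free group $F_2$ is soluble-by-(locally finite). A.~Ould Houcine and F.~Point \cite{OP} looked for statements of this kind among $\aleph_0$-saturated pseudofinite groups. For free subgroups they assumed that the underlying class of finite groups is \emph{weakly of bounded rank}: the soluble radicals have bounded Pr\"ufer rank, and modulo the radical the socle has bounded index. Under this hypothesis, extending work of S.~Black \cite{Bl}, they showed that a group without $F_2$ is nilpotent-by-abelian-by-(uniformly locally finite) \cite[Theorem 6.10]{OP}.

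An $\aleph_0$-saturated group omits $F_2$ exactly when it satisfies a law, so the subject is that of finite groups with a given law. Without a rank hypothesis, the best results that we know are those of F.~Fumagalli, F.~Leinen and O.~Puglisi. They bound the nonsoluble length \cite{FLP1} and, for soluble groups, the Fitting height \cite{FLP2} in terms of a law of the whole group. Much less was known when the law holds only in a Sylow subgroup. J.~Wilson asked whether the $p$-length of a finite $p$-soluble group is bounded in terms of a law of its Sylow $p$-subgroup \cite[Problem 9.68]{Kou}. The theorems of P.~Hall and G.~Higman \cite{HH} and their successors cover bounded exponent and bounded derived length. E.~Khukhro and P.~Shumyatsky \cite{KS} note that the problem is open already for (finite exponent)-by-soluble varieties, and pose its analogue for the non-$p$-soluble length. That analogue was settled for $p=2$ in \cite{FLP1}.

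We prove here an alternative for arbitrary ultraproducts $G$ of finite groups. If $H$ is an ultraproduct of Hall $\pi$-subgroups, then either $H$ contains $F_2$, or $G$ has a finite normal series whose factors are ultraproducts of nilpotent $\pi$-groups, of $\pi'$-groups, or of direct products of nonabelian simple groups (Theorem \ref{alt}). Consequently, for ultraproducts of groups involving a fixed finite set of primes, both amenability and the absence of $F_2$ can be read off from the Sylow subgroups (Theorem \ref{local}). Behind this is a bound on the nilpotent $\pi$-length in terms of a law of a Hall $\pi$-subgroup (Theorem \ref{length}). It solves the problems of Wilson and of Khukhro and Shumyatsky, with bounds independent of $p$ (Corollary \ref{wilson}).

Taking for $\pi$ the set of all primes, we get an alternative for all $\aleph_0$-saturated pseudofinite groups (Corollary \ref{global}). It gives the dichotomy ``free subgroup or amenable'' under a hypothesis much weaker than that of \cite{OP} (Corollary \ref{rank}). These two corollaries can also be deduced from \cite{FLP1,FLP2}, whose bounds are better than ours. We do not prove the dichotomy for all $\aleph_0$-saturated pseudofinite groups. By \cite[Theorem 5.1]{OP}, that is equivalent to a question of Y.~de Cornulier and A.~Mann \cite{CM}; see also \cite[Question 2.15]{KiS}. What remains of it is exactly the nilpotent case.

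The idea of following a point along the initial segments of a word and perturbing the last step is due to M.~Bhattacharjee \cite{Bh} and M.~Ab\'ert \cite{Ab}, and is used in \cite{FLP1}. Our towers of modules are a variant of those of \cite{HH} and of A.~Turull \cite{Tu}. The new point is to evaluate words in a \emph{random} Hall subgroup and to show that they move any given vector to linearly independent positions with high probability. For this we combine the usual Cauchy--Schwarz differencing with an elimination modelled on the proof of the independence of characters.

Section 2 contains notation and quoted results. In Section 3 we construct the towers, and in Section 4 we prove the probabilistic statement. Section 5 gives the theorems on finite groups and Section 6 the alternatives.

\section{Generalities}

We gather in this section the tools used later. Until Section 6, all groups other than the free group $F_k$ on $x_1,\dots,x_k$ are finite.

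\begin{notation}
A \emph{law} of a group is a nontrivial reduced word which vanishes identically on it. We write $x^y=y^{-1}xy$. Modules are finite right modules over prime fields, and $V^*$ is the dual of $V$. If $G$ acts on a group $X$, then $\Aut_G(X)=G/C_G(X)$.
\end{notation}

Let $\pi$ be a set of primes. A group is \emph{$\pi$-soluble} if each composition factor is a $\pi'$-group or has prime order. Such a group has Hall $\pi$-subgroups, they are conjugate, and every $\pi$-subgroup lies in one of them \cite[Section 6.3]{Go}.

\begin{definition}
The \emph{nilpotent $\pi$-length} $\ell(G)=\ell_\pi(G)$ of a $\pi$-soluble group is the least number of $\pi$-factors in a normal series whose factors are nilpotent $\pi$-groups or $\pi'$-groups. We put $\ell(G;X)=\ell(\Aut_G(X))$.
\end{definition}

This is the $p$-length if $\pi=\{p\}$, and the Fitting height if $\pi$ contains all primes. It does not increase in sections, and for normal subgroups $N,N_1,N_2$ we have
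\[
\ell(G)\le \ell(N)+\ell(G/N),\qquad \ell\bigl(G/(N_1\cap N_2)\bigr)=\max_i\ell(G/N_i).
\]
We use two standard facts.

\smallskip
(F1) If $G\ne1$ is $\pi$-soluble, then $O_{\pi'}(G)\times\prod_{q\in\pi}O_q(G)$ contains the generalized Fitting subgroup, and therefore its own centralizer. So one of the nontrivial factors $X$ of this product has $\ell(G;X)\ge\ell(G)-1$.

(F2) A $q$-group $R$ has a characteristic subgroup $D$ with $D/Z(D)$ elementary abelian, such that a $q'$-automorphism of $R$ which is trivial on $D$ is trivial (Thompson's \emph{critical subgroup}). A $q'$-automorphism of $R$ is also trivial if it is trivial on $R/\Phi(R)$, or on a normal subgroup and the corresponding quotient, or, for abelian $R$, on $\Omega_1(R)$ \cite[Chapter 5]{Go}. Hence each of these passages lowers $\ell(G;R)$ by at most $1$.

\smallskip
For any group $G$, let $\lambda_\pi(G)$ be the least number of factors of the second kind in a normal series whose factors are either $\pi$-soluble or direct products of nonabelian simple groups. It is attained by taking alternately the $\pi$-soluble radical and the socle. This series of $G$ cuts out the corresponding series in each normal subgroup. So $\lambda_\pi$ is subadditive in extensions, and on a product of normal subgroups it is the maximum of its values on the factors. We write $\lambda_p$ for $\lambda_{\{p\}}$. The next two results depend on the classification of finite simple groups.

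\begin{theorem}[{\cite[Theorem 1.1]{KS}}]\label{ks}
If all $p$-soluble subgroups of $G$ have $p$-length at most $n$, then $\lambda_p(G)\le 2n+1$.
\end{theorem}

\begin{theorem}[\cite{Jo}]\label{jones}
Only finitely many finite nonabelian simple groups satisfy a given law.
\end{theorem}

\begin{definition}
A \emph{random tuple} $g=(g_1,\dots,g_k)$ of a $\pi$-soluble group $G$ is obtained by choosing a Hall $\pi$-subgroup uniformly, and then $k$ independent uniform elements of it.
\end{definition}

The image of $g$ in a quotient of $G$ is a random tuple of that quotient. The distribution of $g$ is invariant under permutation and inversion of coordinates, and under $g\mapsto ege^{-1}$ for $e\in G$. If $Q$ is a normal $\pi$-subgroup and $a\in Q^k$, it is also invariant under $g\mapsto ag=(a_1g_1,\dots,a_kg_k)$.

Finally we recall the Fox derivatives $\partial_j:F_k\to\mathbb ZF_k$ \cite{Fox}. They satisfy
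\[
\partial_jx_i=\delta_{ij},\qquad \partial_j(uv)=\partial_ju+u\,\partial_jv,\qquad u-1=\sum_j(\partial_ju)(x_j-1).
\]
For a reduced word $v$ we have $\partial_jv=\sum\pm v'$, where $v'$ runs over the words such that $v'$ and $v'x_j$ are both initial segments of $v$. Let $Q_0\le Q$ be normal subgroups of $G$ with $M=Q/Q_0$ elementary abelian. We view $\lambda\in M^*$ as a function on $Q$, so that $(\lambda x)(c)=\lambda(xcx^{-1})$. Induction on the length of $v$ gives
\begin{equation}\label{fox}
\lambda\bigl(v(ag)v(g)^{-1}\bigr)=\sum_j\bigl(\lambda\,\partial_jv(g)\bigr)(a_j)\qquad(g\in G^k,\ a\in Q^k).
\end{equation}

\section{Deep modules}

We show in this section that a module on which a group acts with large length contains a long tower of a simple shape. The set $\pi$ is fixed.

\begin{definition}\label{deep}
Every nonzero $G$-module is \emph{$0$-deep}. A nonzero $G$-module $V$ of characteristic $p$ is \emph{$(h+1)$-deep} if $\Aut_G(V)$ has a normal $q$-subgroup $Q$, with $q\ne p$ and $\{p,q\}\cap\pi\ne\emptyset$, such that one of the following holds and the $G$-module $M$ is $h$-deep:
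\begin{itemize}
\item[(a)] $Q$ is elementary abelian, $C_V(Q)=0$, and $M=Q$;
\item[(b)] $|Q'|=q$, $C_V(Q')=0$, and $M=Q/Z(Q)$.
\end{itemize}
\end{definition}

In case (b) the group $M$ is elementary abelian, and commutation defines a nondegenerate alternating form on it.

\begin{lemma}\label{basic}
Let $V$ be $h$-deep.
\begin{enumerate}
\item $V$ is $h'$-deep for $h'\le h$. Its dual and its nonzero submodules are $h$-deep.
\item $|\Aut_G(V)|\ge2^h$.
\item Let $h\ge1$ and $H\le\Aut_G(V)$, and suppose that $H\cap Q$ maps onto $M$. Then $H\cap Q$ satisfies the same condition \textup{(a)} or \textup{(b)} as $Q$, with the same $M$. In particular $C_V(H)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $h$; the first assertion of (1) is then immediate. As $q\neq p$, the same $Q$ and $M$ serve for $V^*$. Let $W\ne0$ be a submodule. In case (a) the image of $Q$ on $W$ is a nonzero quotient of $M$, that is, the dual of a nonzero submodule of $M^*$. In case (b) the kernel of $Q$ on $W$ meets $Q'$ trivially, so it is central and $M$ is unchanged. This proves (1). Part (2) holds because $Q\ne1$ acts trivially on $M$. In (3), case (a) is trivial. In case (b) we have $Q=(H\cap Q)Z(Q)$, so $(H\cap Q)'=Q'$ and $Z(H\cap Q)=H\cap Z(Q)$.
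\end{proof}

\begin{proposition}\label{tower}
Let $f(h)=4(2^h-1)$. Let $G$ be $\pi$-soluble and let $V\ne0$ be a $G$-module with $\ell(G;V)\ge f(h)$. Then some subgroup of $G$ has an $h$-deep submodule in $V$.
\end{proposition}

\begin{proof}
This is clear for $h=0$. Put $f=f(h)$ and suppose $\ell(G;V)\ge f(h+1)=2f+4$. We may assume $G\le GL(V)$. Let $p$ be the characteristic.

\emph{Step 1. There are a prime $q\ne p$ with $\{p,q\}\cap\pi\ne\emptyset$ and a $q$-subgroup $R$ with $\ell(N_G(R);R)\ge2f+2$.}

Let $B=O_p(G)$ if $p\in\pi$, and $B=O_{\pi'}(G)$ otherwise. Apply (F1) to $\bar G=G/B$ to get $X\neq1$ with $\ell(\bar G;X)\ge2f+2$. If $X=O_q(\bar G)$ with $q\in\pi$, then $q\ne p$ and we put $\bar R=X$.

Otherwise $X=O_{\pi'}(\bar G)$, and then $p\in\pi$. For each prime $q$ dividing $|X|$ choose a Sylow $q$-subgroup $R_q$ of $X$, and let $K_q=XC_{\bar G}(R_q)$. By the Frattini argument $K_q$ is normal in $\bar G$, and $\bar G/K_q$ is a quotient of $N_{\bar G}(R_q)/C_{\bar G}(R_q)$. The index of $C_{\bar G}(R_q)$ in $K_q$ is a $\pi'$-number. So by Sylow's theorem a $\pi$-element of prime power order in $\bigcap_qK_q$ centralizes some Sylow $q$-subgroup of $X$ for every $q$, and hence centralizes $X$. Thus $(\bigcap_q K_q)/C_{\bar G}(X)$ is a $\pi'$-group, and $\ell(\bar G/K_q)\ge2f+2$ for some $q$. We put $\bar R=R_q$.

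In both cases $q$ does not divide $|B|$. Let $R$ be a Sylow $q$-subgroup of the preimage of $\bar R$. Then $R\cong\bar R$, and $N_G(R)$ maps onto $N_{\bar G}(\bar R)$ by the Frattini argument.

\emph{Step 2. The abelian case.} Let $G_0=N_G(R)$, let $D$ be a critical subgroup of $R$, and let $A=\Omega_1(Z(D))$. Then $\ell(G_0;D)\ge2f+1$. Suppose that $\ell(G_0;A)\ge f$. By induction some $G_1\le G_0$ has an $h$-deep submodule $A_1\le A$. Now $V=[V,A_1]\oplus C_V(A_1)$, so $A_1$ acts on $[V,A_1]$ faithfully and without nonzero fixed vectors. Hence $[V,A_1]$ is an $(h+1)$-deep module for $G_1A_1$, of type (a).

\emph{Step 3. The remaining case.} Suppose that $\ell(G_0;A)<f$; in particular $h\ge1$. Then $\ell(G_0;Z(D))\le f$, so $T=C_{G_0}(Z(D))$ satisfies $\ell(T;D)\ge f+1$. The homogeneous components of $V$ for $Z(D)$ are $T$-invariant, and $D$ embeds in the product of its images on them. So on some component $W$ the image $D_W$ of $D$ has $\ell(T;D_W)\ge f+1$. We replace $T$ by its image in $GL(W)$. The image $Z$ of $Z(D)$ is cyclic and central in $T$, and its nontrivial elements fix no nonzero vector of $W$. The group $D_W'\le Z$ has order at most $q$, and $\ell(T;D_W/Z)\ge f$.

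By induction some $T_1\le T$ has an $h$-deep submodule $M_1=D_1/Z$ in $D_W/Z$. By Lemma \ref{basic} we may take $M_1$ irreducible. Then either $Z(D_1)=Z$ or $D_1$ is abelian. In the first case $W$ is an $(h+1)$-deep module for $T_1D_1$, of type (b).

Let $D_1$ be abelian. As $h\ge1$, the group $\Aut_{T_1}(M_1)$ has a normal $q_1$-subgroup, with $q_1\ne q$, which fixes no nonzero vector of $M_1$. Let $Y$ be a Sylow $q_1$-subgroup of its preimage in $T_1$. By the Frattini argument, $T_2=N_{T_1}(Y)$ induces on $M_1$ the same group as $T_1$. By coprime action $D_1=Z\times A_1$ with $A_1=[D_1,Y]$, and $A_1\cong M_1$ as $T_2$-modules. As in Step 2, $[W,A_1]$ is an $(h+1)$-deep module for $T_2A_1$.
\end{proof}

\section{Random words, linear independence}

This section contains the main argument. A \emph{tree} is a finite nonempty set $S\subseteq F_k$ of reduced words which is closed under taking initial segments. Let $\alpha_S(h)$ be the supremum of
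\[
\Pr\Bigl[\,\sum_{s\in S}y_s\,s(g)=0\Bigr]
\]
over all sets $\pi$, all $\pi$-soluble groups $G$, all $h$-deep $G$-modules $V$, and all families $(y_s)$ in $V$ which are not identically zero. Here $g$ is a random tuple of $G$. Let $\beta_S(h)$ be the corresponding supremum of $\Pr[y\,t(g)=z\,s(g)]$, over $s\ne t$ in $S$ and nonzero $y,z\in V$. Both functions are nonincreasing in $h$.

\begin{theorem}\label{random}
For every tree $S$ we have $\alpha_S(h)\to0$ as $h\to\infty$.
\end{theorem}

Since $\alpha_{\{1\}}=0$, the theorem follows by induction on $|S|$ from the next two propositions.

\begin{proposition}\label{two}
If $\alpha_{S'}(h)\to0$ for all trees $S'$ with $|S'|<|S|$, then $\beta_S(h)\to0$.
\end{proposition}

\begin{proposition}\label{many}
If $\beta_S(h)\to0$, then $\alpha_S(h)\to0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{two}]
Fix $s\ne t$ in $S$. By symmetry we may assume that $t$ is not an initial segment of $s$, and that $t=t'x_1$ as a reduced word. Put $u=ts^{-1}$. Let $S'$ be the tree of initial segments of $s$ and $t'$, and let $\eta(h)=\alpha_{S'}(h)$. Then $\eta(h)\to0$.

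We begin with two claims. In both, $Q$ is a normal $q$-subgroup of $G$, $M=Q/Q_0$ is an $h$-deep module, $H\le G$ and $x\in G$. We let $U\le M^*$ be the annihilator of $H\cap Q$, and $\A$ an event depending only on the image of $g$ in $G/Q$. For fixed $g$, the set $Q\cap Hxu(g)^{-1}$ is empty or a coset of $H\cap Q$. So every $\lambda\in U$ is constant on it.

\smallskip
\emph{Claim 1. Let $q\in\pi$. If $U\ne0$, then $\Pr[\A,\ u(g)\in Hx]\le\frac12\Pr[\A]+\eta(h)$. If $|U|\ge m\geq2$, then $\Pr[u(g)\in Hx]\le1/m+m^2\eta(h)$.}

Call $g$ \emph{bad} for $\lambda\ne0$ if $\lambda\,\partial_ju(g)=0$ for all $j$. This implies $\lambda u(g)=\lambda$. Since $\partial_1u=\partial_1t-u\,\partial_1s$, it therefore implies
\[
\lambda\,(\partial_1t-\partial_1s)(g)=0.
\]
The element $\partial_1t-\partial_1s$ is supported on $S'$, because $tx_1$ is an initial segment of neither $s$ nor $t$. The coefficient of $t'$ in it is $1$, because $t$ is not an initial segment of $s$. As $M^*$ is $h$-deep, $g$ is bad for a given $\lambda$ with probability at most $\eta(h)$.

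Replace $g$ by $ag$ with $a$ uniform in $Q^k$. This changes neither the distribution of $g$ nor $\A$. Let $U_0\le U$, and suppose that $g$ is bad for no nonzero element of $U_0$. By \eqref{fox}, the element $u(ag)u(g)^{-1}$ then defines a uniformly distributed functional on $U_0$. So $u(ag)\in Hx$ for a proportion at most $1/|U_0|$ of all $a$. For the first assertion take a line as $U_0$. For the second take $U_0$ minimal with $|U_0|\ge m$; it contains at most $m^2$ lines.

\smallskip
\emph{Claim 2. For any $q$,}
\[
\Pr[\A,\ u(g)\in Hx]\le\frac1{|U|}\sum_{\lambda\in U}\Pr[\A,\ \lambda u(g)=\lambda].
\]

Replace $g$ by $ege^{-1}$ with $e$ uniform in $Q$. The value of $\lambda$ on $u(ege^{-1})u(g)^{-1}$ is $(\lambda-\lambda u(g))(e)$. So $u(ege^{-1})\in Hx$ for a proportion of all $e$ which is at most
\[
|U(1-u(g))|^{-1}=|\{\lambda\in U:\lambda u(g)=\lambda\}|/|U|.
\]
Averaging over $g$ proves the claim.

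\smallskip
Let $\beta(h)$ be the supremum of $\Pr[y\,u(g)=z]$ over $h$-deep modules and nonzero $y,z$. Let $\gamma(h)$ be the same supremum over the modules whose characteristic is not in $\pi$ (or $0$ if there are none). We have to show that $\beta(h)\to0$. Fix $m\ge2$, choose $L$ with $2^L>m!$, and put $n=2mL$. Let $h>n+L$, and write $\eta=\eta(h-n-1)$ and $\gamma=\gamma(h-n-1)$.

Let $V=M_0$ be $h$-deep. Iterating Definition \ref{deep} gives modules $M_i$, groups $G_i=\Aut_G(M_i)$, and normal $q_i$-subgroups $Q_i$ of $G_{i-1}$ with quotient $M_i$. The group $G_i$ is a quotient of $G_{i-1}/Q_i$. If the event $y\,u(g)=z$ is not empty, it says that $u(g)\in Hx$, where $H$ is the stabilizer of $y$ and $yx=z$. Let $\A_i$ be the event that this holds in the quotient $G_i$, and let $\phi_i=\Pr[\A_i]$. Then $\A_0\subseteq\A_1\subseteq\cdots$, and we must bound $\phi_0$.

Let $H_i$ be the image of $H$ in $G_i$, and let $U_i\le M_i^*$ be the annihilator of $H_{i-1}\cap Q_i$. It is $H$-invariant, and $U_1\ne0$ by Lemma \ref{basic}(3). We claim that
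\begin{equation}\label{gain}
\phi_{i-1}\le\tfrac34\phi_{i+1}+\eta\qquad\text{if $i\le n$ and $U_i\ne0$.}
\end{equation}
If $q_i\in\pi$, Claim 1 gives the stronger bound $\phi_{i-1}\le\frac12\phi_i+\eta$. If $q_i\notin\pi$, then $q_{i+1}\in\pi$. For $0\ne\lambda\in U_i$, apply Claim 1 in $G_i$ to $Q_{i+1}$ and the stabilizer of $\lambda$. The relevant annihilator is nonzero by Lemma \ref{basic}(3) for $M_i^*$, so
\[
\Pr[\A_{i+1},\ \lambda u(g)=\lambda]\le\tfrac12\phi_{i+1}+\eta.
\]
As at least half of the elements of $U_i$ are nonzero, Claim 2 gives \eqref{gain}.

Suppose first that every index $i\le n$ with $U_i\ne0$ is followed within $L$ steps by another one. Then there are $2m$ such indices in $[1,n]$. Applying \eqref{gain} to every second one, we get $\phi_0\le(3/4)^m+m\eta$.

Otherwise there is $i\le n$ with $U_i\ne0$ and $U_{i+1}=\dots=U_{i+L}=0$. By Lemma \ref{basic}(3), $M_i$ is $L$-deep as an $H$-module, and hence so is $U_i\le M_i^*$. Thus $H$ induces more than $m!$ permutations of $U_i$, and $|U_i|>m$. Claim 1 gives $\phi_{i-1}\le1/m+m^2\eta$ if $q_i\in\pi$. Claim 2 gives $\phi_{i-1}\le1/m+\gamma$ if $q_i\notin\pi$. If the characteristic of $V$ is not in $\pi$, then $q_1\in\pi$. In that case either $i=1$, or $\phi_0\le\frac12\phi_1+\eta\le\frac12\phi_{i-1}+\eta$.

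Altogether, with $\theta=(3/4)^m+1/m+(m^2+1)\eta$, we have
\[
\beta(h)\le\theta+\gamma(h-n-1),\qquad\gamma(h)\le\theta+\tfrac12\gamma(h-n-1).
\]
Let $h\to\infty$ and then $m\to\infty$. The second inequality gives $\lim\gamma(h)=0$, and the first then gives $\lim\beta(h)=0$.
\end{proof}

For Proposition \ref{many} we need a way to eliminate all terms but one from a linear relation.

\begin{lemma}\label{elim}
Let $G$ act on a vector space, let $y,z_1,\dots,z_r$ be vectors, let $u_1,\dots,u_r\in G$ and $u_0=1$, and let $C\le Q\trianglelefteq G$. Let $\delta$ be the proportion of $e\in Q$ such that $ye+\sum_iz_ieu_i=0$. Choose $b_1,\dots,b_r$ successively, with $b_i$ uniform in
\[
C_i=C_C\bigl(\{b_l^{u_lu_j^{-1}}:1\le l<i,\ 0\le j\le r\}\bigr),
\]
and choose $e$ uniformly in $Q$, independently of them. Then, with probability at least $\delta^{2^r}$,
\begin{equation}\label{star}
ye\,(b_1-b_1^{u_1})\cdots(b_r-b_r^{u_r})=0.
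\end{equation}
\end{lemma}

\begin{proof}
Let $Y_0$ be the set of solutions $e$, and let $Y_i=\{e\in Y_{i-1}:eb_i\in Y_{i-1}\}$. Given $b_1,\dots,b_{i-1}$, the expected density of $Y_i$ in $Q$ is the mean square of the densities of $Y_{i-1}$ in the cosets of $C_i$. This is at least the square of the density of $Y_{i-1}$. By convexity, $\Pr[e\in Y_r]\ge\delta^{2^r}$.

Put $z_0=y$, $\rho_{0j}=1$ and $\rho_{ij}=\rho_{i-1,j}(b_i-b_i^{u_iu_j^{-1}})$. We show by induction on $i$ that
\[
\sum_{j=0}^rz_je\,\rho_{ij}u_j=0\qquad(e\in Y_i).
\]
Take the relation for $i-1$ at $eb_i$, and subtract the relation for $i-1$ at $e$ multiplied on the right by $b_i^{u_i}$. This gives the relation for $i$, since $b_i$ commutes with $\rho_{i-1,j}$ and $u_jb_i^{u_i}=b_i^{u_iu_j^{-1}}u_j$. Finally $\rho_{rj}=0$ for $j\ge1$, because its $j$th factor vanishes. What is left is \eqref{star}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{many}]
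Let $r=|S|-1\ge1$. Fix $m\ge2$ and put $n=m+9r^2$. Let $V$ be $h$-deep, with $h$ large in terms of $m$ and $r$. We may assume that $G$ acts faithfully. Let $Q,q,M$ be as in Definition \ref{deep}; a bar denotes images in $M$. We extend the scalars of $V$ to an algebraic closure $K$.

Given $(y_s)$, choose $t$ with $y=y_t\ne0$. List the other elements of $S$ as $s_1,\dots,s_r$, and put $z_i=y_{s_i}$ and $u_i=s_i(g)t(g)^{-1}$. Let $\delta(g)$ be the proportion in Lemma \ref{elim}. By invariance under $g\mapsto ege^{-1}$, the probability to be estimated is the expectation of $\delta(g)$.

Call an event \emph{negligible} if its probability is at most $c\,\beta_S(h-2)$, with $c$ depending only on $m$ and $r$. We show that either the relation $\sum y_ss(g)=0$ is itself negligible, or for $g$ outside a negligible event we can choose $C$ so that \eqref{star} has probability at most
\[
\epsilon_m=2r/m+(1-2^{-r})^m+r2^{-m}.
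\]
This gives $\limsup_h\alpha_S(h)\le\epsilon_m^{1/2^r}$, and letting $m\to\infty$ finishes the proof. We take $C=Q$ except in the last subcase.

Put $d_i=b_i^{u_i}b_i^{-1}$. A vector is killed by $b_i-b_i^{u_i}$ exactly when it is fixed by $d_i$. We have $\bar d_i=\bar b_i(u_i-1)$, and $\lambda(d_i)=(\lambda u_i^{-1}-\lambda)(b_i)$ for $\lambda\in M^*$. For a fixed $\lambda\ne0$, the event $\lambda u_i=\lambda$ says that $\lambda s_i(g)=\lambda t(g)$, so it is negligible. Hence:

\smallskip
(N1) If $U\le M^*$ is a fixed line, or a fixed subspace with $|U|\le m^n$, then outside a negligible event every $u_i^{-1}-1$ is injective on $U$.

\medskip
\emph{Case \textup{(a)}.} Using a primitive $q$th root of unity in $K$, identify the characters of $Q$ with $M^*$. Then $V=\bigoplus_{\lambda\ne0}V_\lambda$ and $V_\lambda x=V_{\lambda x}$. Let $X_s$ be the set of $\lambda$ at which $y_s$ has a nonzero component, and choose $t$ so that the span of $X_t$ has the largest dimension. The $b_i$ are independent and uniform in $Q$. Equation \eqref{star} says that for every $\lambda\in X_t$ some $\lambda(d_i)$ is $0$.

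If $q\ge m$, fix $\lambda\in X_t$. By (N1) we may assume that each $\lambda(d_i)$ is uniform in $\mathbb F_q$. Then \eqref{star} has probability at most $r/m$.

If $q<m$ and $X_t$ contains linearly independent elements $\lambda_1,\dots,\lambda_m$, apply (N1) to their span. The $mr$ values $\lambda_l(d_i)$ are then independent and uniform. So \eqref{star} has probability at most $(1-2^{-r})^m$.

Otherwise $|X_s|\le m^m$ for all $s$. Fix $\lambda\in X_t$. The relation $\sum y_ss(g)=0$ forces $\lambda t(g)=\mu s_i(g)$ for some $i$ and some $\mu\in X_{s_i}$. This event is negligible.

\medskip
\emph{Case \textup{(b)}.} The centralizer in $Q$ of one element contains $Z(Q)$ and has index at most $q$. So $\bar C_i$ has codimension at most $r^2$ in $\bar C$. The stabilizer $Q_v$ of a nonzero vector $v$ meets $Q'$ trivially, so it is abelian. We first prove the following.

\smallskip
(N2) Outside a negligible event, every $u_i-1$ has rank at least $2n$ on $M$.

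\smallskip
Let $Q_2\trianglelefteq\Aut_G(M)$ and $M_2$ be given by Definition \ref{deep} for $M$, so that $M_2$ is $(h-2)$-deep. Suppose that $Q_2$ is of type (a). Its weights on $M$, over an algebraic closure, form a $G$-invariant set $\Omega$ of nonzero elements of $M_2^*$. Lemma \ref{basic}, applied to the span of $\Omega$, gives $|\Omega|!\ge2^{h-2}$. So we can fix $4n$ weights, and outside a negligible event $u_i$ moves all of them. On the sum of the weight spaces that it moves, the fixed space of $u_i$ has at most half the dimension. Hence $\rk(u_i-1)\ge2n$.

Suppose that $Q_2$ is of type (b). Outside a negligible event, $u_i$ acts nontrivially on $M_2$. Then some commutator $[[u_i,c],c']$ with $c,c'\in Q_2$ generates $Q_2'$, and so fixes no nonzero vector of $M$. Since $\rk([a,b]-1)\le2\rk(a-1)$, we get $\dim M\le4\rk(u_i-1)$. The absolutely irreducible representations of $Q_2$ which are nontrivial on $Q_2'$ have degree $|M_2|^{1/2}$, and $|M_2|!\ge2^{h-2}$. So $\dim M\ge8n$ for large $h$. This proves (N2), which we assume from now on.

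\smallskip
\emph{Subcase $q\ge m$.} Given the earlier choices, $\bar d_i$ is uniform in the nonzero space $\bar C_i(u_i-1)$. So with probability at least $1-r/m$ no $d_i$ is central. Fix such $b_1,\dots,b_r$. Projecting onto a direct summand, we may assume that $y$ is a nonzero vector of an irreducible $KQ$-module $W$, on which $Q'$ acts by nontrivial scalars. As $d_i$ is conjugate to every element of $d_iQ'$, its fixed space has dimension at most $\dim W/q$. So the kernel $W_0$ of $\prod_i(b_i-b_i^{u_i})$ has dimension at most $r\dim W/q$.

Choose a basis $ye_1,\dots,ye_N$ of $W$ with $e_l\in Q$. For every $e$, at most $\dim W_0$ of the vectors $ye_le$ lie in $W_0$. Averaging over $e$ gives $\Pr[ye\in W_0]\le r/q$. So \eqref{star} has probability at most $2r/m$.

\smallskip
It remains to treat $q<m$. Let $\Sigma$ be the set of nonzero vectors $y\rho$, where $\rho\in KE$ for some subgroup $E\le Q$ generated by at most $2r+1$ elements. This set does not depend on $g$.

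\smallskip
\emph{Subcase $q<m$, with $\dim\overline{Q_v}<n$ for all $v\in\Sigma$.} Put $v_i=ye\prod_{l\le i}(b_l-b_l^{u_l})$. Condition on $e,b_1,\dots,b_{i-1}$, and suppose that $v_{i-1}\ne0$. Then $v_{i-1}\in\Sigma$, and $v_i=0$ requires $\bar d_i\in\overline{Q_{v_{i-1}}}$. But $\bar d_i$ is uniform in a space of dimension at least $2n-r^2\ge n+m$. So this has probability at most $2^{-m}$, and \eqref{star} has probability at most $r2^{-m}$.

\smallskip
\emph{Subcase $q<m$, with some $v=y\rho\in\Sigma$ fixed by a subgroup $H\le Q$ such that $\dim\bar H=n$.} Let $E$ be as above with $\rho\in KE$. Let $C$ consist of the $b\in Q$ such that $b,b^{u_1},\dots,b^{u_r}$ centralize $E$. Then $\bar C_i$ has codimension at most $r^2+(r+1)(2r+1)$ in $M$. Commutation identifies $\bar H$ with a fixed $n$-dimensional subspace $U\le M^*$. By (N1) we may assume that each $u_i^{-1}-1$ is injective on $U$.

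Put $v_i=ve\prod_{l\le i}(b_l-b_l^{u_l})$. The element $e^{-1}\rho e$ lies in $K[EQ']$, so it commutes with all $b_l$ and $b_l^{u_l}$. Multiplying \eqref{star} by it gives $v_r=0$, whereas $v_0\ne0$.

Condition on $e,b_1,\dots,b_{i-1}$, and suppose that $v_{i-1}\ne0$. This vector is fixed by the centralizer in $H^e$ of the elements $b_l,b_l^{u_l}$ with $l<i$. That centralizer corresponds to a subspace $U'\le U$ of codimension at most $2r$. If $v_i=0$, then $d_i$ lies in the abelian group $Q_{v_{i-1}}$, so it commutes with that centralizer. This means that $b_i$ is annihilated by $U'(u_i^{-1}-1)$. These are at least
\[
n-2r-r^2-(r+1)(2r+1)\ge m
\]
independent linear conditions on $\bar C_i$. So $v_i=0$ has conditional probability at most $2^{-m}$, and \eqref{star} has probability at most $r2^{-m}$.
\end{proof}

\section{Laws, lengths}

We now derive the results on finite groups. The first does not use the classification of finite simple groups.

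\begin{theorem}\label{length}
For every nontrivial word $w$ there is an integer $n(w)$ with the following property. If $\pi$ is any set of primes and $G$ is a finite $\pi$-soluble group whose Hall $\pi$-subgroups satisfy $w$, then $\ell_\pi(G)\le n(w)$.
\end{theorem}

\begin{corollary}\label{wilson}
Suppose that the Sylow $p$-subgroups of a finite group $G$ satisfy $w$. Then every $p$-soluble subgroup of $G$ has $p$-length at most $n(w)$, and $\lambda_p(G)\le2n(w)+1$.
\end{corollary}

\begin{proof}
Take $\pi=\{p\}$ and apply Theorem \ref{ks}.
\end{proof}

\begin{theorem}\label{series}
Suppose that a finite group $G$ has a Hall $\pi$-subgroup $H$ which satisfies $w$. Then $G$ has a normal series, of length bounded in terms of $w$ only, in which each factor is a nilpotent $\pi$-group, a $\pi'$-group, or a direct product of nonabelian simple groups.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{length}]
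Let $S$ be the tree of initial segments of $w$. By Theorem \ref{random} there is $h$ with $\alpha_S(h)<1$. We show that $n(w)=f(h)+1$ works.

Suppose that $\ell(G)\ge f(h)+2$. We may assume $O_{\pi'}(G)=1$. By (F1) and (F2) there is $p\in\pi$ such that, with $R=O_p(G)$, the module $M=R/\Phi(R)$ is nonzero and $\ell(G;M)\ge f(h)$. By Proposition \ref{tower}, some $G_1\le G$ has an $h$-deep submodule $V\le M^*$.

Let $g$ be a tuple from a Hall $\pi$-subgroup of $G_1$. Then $\langle g\rangle R$ is a $\pi$-subgroup of $G$, so it satisfies $w$. By \eqref{fox} we have $\lambda\,\partial_jw(g)=0$ for all $\lambda\in M^*$ and all $j$. If $x_j$ occurs in $w$, then $\partial_jw$ is a nonempty sum of distinct elements of $S$ with signs. Taking $0\ne\lambda\in V$, we get $\alpha_S(h)=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{series}]
For normal subgroups $Y\le X$ of $G$, the group $(H\cap X)Y/Y$ is a Hall $\pi$-subgroup of $X/Y$. So by Theorem \ref{length} the $\pi$-soluble factors of a normal series can be refined as required, using characteristic subgroups. It is therefore enough to bound $\lambda_\pi(G)$. Put $c=2n(w)+1$. By Corollary \ref{wilson}, $\lambda_q(G)\le c$ for all $q\in\pi$. If $2\in\pi$, then $\lambda_\pi(G)\le\lambda_2(G)\le c$ by the Feit--Thompson theorem.

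Let $2\notin\pi$. Then $H$ is soluble, and its Fitting height is at most $n(w)$ by Theorem \ref{length}. For $q\in\pi$ let $N_q$ be the normal closure of $O_q(H)$ in $G$. We show that $\lambda_\pi(N_q)\le c+1$.

Consider a nonabelian chief factor $X/Y=S_1\times\dots\times S_m$ of $G$ whose order is divisible by some $p\in\pi\setminus\{q\}$, and work modulo $Y$. The Hall $\pi$-subgroup $H\cap S_i$ of $S_i$ contains an element $a$ of order $p$. If $x\in O_q(H)$ moved $S_i$, then $a^{-1}a^x\in O_q(H)$ would have order $p$, which is impossible. So $N_q$ normalizes every $S_i$. Since outer automorphism groups of finite simple groups are soluble, the soluble residual of $\Aut_{N_q}(X/Y)$ is trivial or is the group of inner automorphisms of $X/Y$.

Let $C$ be the intersection of the centralizers in $N_q$ of all these chief factors. The soluble residual of $N_q/C$ is a subdirect product of nonabelian simple groups, and hence a direct product of such groups. So $\lambda_\pi(N_q/C)\le1$. No nonabelian composition factor of $C$ has order divisible by a prime in $\pi\setminus\{q\}$, so $\lambda_\pi(C)\le\lambda_q(C)\le c$. This proves the bound for $N_q$.

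Thus $N=\prod_qN_q$ has $\lambda_\pi(N)\le c+1$ and contains the Fitting subgroup of $H$. Induction on the Fitting height of $H$ gives $\lambda_\pi(G)\le(c+1)n(w)$.
\end{proof}

\section{Free subgroups, alternatives}

We return to pseudofinite groups. A group is \emph{uniformly locally finite} if the orders of its $d$-generated subgroups are bounded for every $d$. We use the following facts from \cite[Sections 2, 3 and 5]{OP}. An $\aleph_0$-saturated group contains $F_2$ or satisfies a law. A pseudofinite group of finite exponent is uniformly locally finite, by Zelmanov's solution of the restricted Burnside problem. An amenable $\aleph_0$-saturated group is uniformly amenable.

In the next two theorems $G=\prod_\U G_i$, where the $G_i$ are finite and $\U$ is a nonprincipal ultrafilter on $\mathbb N$. By a \emph{Hall subgroup} of $G$ we mean a group $H=\prod_\U H_i$, where $H_i$ is a Hall $\pi_i$-subgroup of $G_i$. The sets $\pi_i$ may vary with $i$. If each $\pi_i$ is a single prime, we call $H$ a \emph{Sylow subgroup}. Both $G$ and $H$ are $\aleph_0$-saturated.

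\begin{theorem}\label{alt}
Let $H$ be a Hall subgroup of $G$. Then either $H$ contains $F_2$, or $G$ has a finite normal series in which each factor is an ultraproduct of nilpotent $\pi_i$-groups, of $\pi_i'$-groups, or of direct products of nonabelian simple groups.
\end{theorem}

\begin{proof}
If $H$ does not contain $F_2$, then almost all $H_i$ satisfy one law. The series of Theorem \ref{series} for these $G_i$ have bounded length. So almost all of them have the same length and the same pattern of types. Take their ultraproduct.
\end{proof}

\begin{theorem}\label{local}
Let $H^{(1)},\dots,H^{(n)}$ be Hall subgroups of $G$ such that every prime dividing $|G_i|$ divides some $|H_i^{(j)}|$. Suppose that the nonabelian composition factors of the $G_i$ have bounded order. Then either some $H^{(j)}$ contains $F_2$, or $G$ has a finite subnormal series whose factors are uniformly locally finite or sections of the $H^{(j)}$. In particular:
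\begin{enumerate}
\item $G$ contains $F_2$ if and only if some $H^{(j)}$ does;
\item $G$ is amenable if and only if every $H^{(j)}$ is.
\end{enumerate}
This applies to the Sylow subgroups whenever the $G_i$ involve only a fixed finite set of primes.
\end{theorem}

\begin{proof}
Suppose that no $H^{(j)}$ contains $F_2$. Then they all satisfy laws. Apply Theorem \ref{alt} to $H^{(1)}$. The factors of the first type are sections of $H^{(1)}$. Those of the third type have finite exponent, and so are uniformly locally finite. Those of the second type come from normal sections of the $G_i$. They have $n-1$ Hall subgroups which cover their primes and are sections of $H^{(2)},\dots,H^{(n)}$. Induction on $n$ gives the series.

Amenability and the property of satisfying some law both pass to sections and extensions, and both exclude $F_2$. This gives (1) and (2). For the last sentence, the classification shows that only finitely many simple groups involve a given finite set of primes.
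\end{proof}

\begin{remark}
Neither finiteness condition can be dropped. If the nonabelian composition factors are unbounded along $\U$, then $G$ contains $F_2$ by Theorem \ref{jones}. The iterated regular wreath products of cyclic groups of distinct prime orders have abelian Sylow subgroups and unbounded Fitting height. By Theorem \ref{length}, their ultraproducts contain $F_2$.
\end{remark}

We finish with the case in which $\pi$ contains all primes.

\begin{corollary}\label{global}
An $\aleph_0$-saturated pseudofinite group omits $F_2$ if and only if it has a finite normal series in which each factor is uniformly locally finite or embeds in an ultraproduct of finite nilpotent groups with a common law.
\end{corollary}

\begin{proof}
A group with such a series satisfies a law. Conversely, let the group satisfy a law, and embed it elementarily in an ultraproduct of finite groups. Almost all of these satisfy the law. By Theorems \ref{series} and \ref{jones}, they have normal series of bounded length whose factors are nilpotent or of bounded exponent. Take the ultraproduct of these series and intersect it with the given group.
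\end{proof}

\begin{corollary}\label{rank}
Let $\C$ be a class of finite groups and $r$ an integer. Suppose that for all $E\in\C$, all $N\trianglelefteq E$ and all primes $p$, the group $O_p(E/N)$ has a subnormal series of length at most $r$ in which each factor is abelian, or has exponent at most $r$, or has Pr\"ufer rank at most $r$. Let $G$ be an $\aleph_0$-saturated model of the theory of $\C$. Then either $G$ contains $F_2$, or $G$ has a finite subnormal series with abelian or uniformly locally finite factors. In the second case $G$ is uniformly amenable.
\end{corollary}

\begin{proof}
Argue as in the previous proof, with an ultraproduct of members of $\C$. Each nilpotent factor is a direct product of subgroups of groups $O_p(E/N)$. Insert trivial factors so that the given series follow the same pattern for all $p$. We obtain a series of length at most $3r$ whose factors are abelian, of exponent dividing $r!$, or of rank at most $r$. An ultraproduct of finite groups of rank at most $r$ which satisfies a law is nilpotent-by-abelian-by-finite \cite{Bl}, \cite[Theorem 6.1]{OP}. The result follows.
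\end{proof}

\begin{remark}
A class which is weakly of bounded rank satisfies this hypothesis. Indeed $O_p(E/N)$ is then an extension of a section of the radical by a group of bounded order. The hypothesis also holds for the class of groups with abelian Sylow subgroups, and for the groups $A_5\wr C_p$ with $p$ prime. A nonprincipal ultraproduct of the latter satisfies a law, has infinite exponent, and has no nontrivial soluble normal subgroup. So the conclusion of \cite[Theorem 6.10]{OP} has to be relaxed once the rank hypothesis is dropped.
\end{remark}

By Corollary \ref{global}, the statement that every $\aleph_0$-saturated pseudofinite group contains $F_2$ or is amenable is equivalent to a positive answer to the following question, which we leave open.

\begin{question}
Is an ultraproduct of finite nilpotent groups amenable whenever it satisfies a law?
\end{question}

\end{document}
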